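\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\pa}{\partial}
\newcommand{\om}{\omega}
\newcommand{\vt}{\vartheta}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fs}{\mathfrak s}
\newcommand{\bL}{\mathbf L}
\newcommand{\bP}{\mathbf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

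\title[Incompressible Euler limit beyond acoustic shocks]{The incompressible Euler limit of the Boltzmann equation in a channel beyond the formation of acoustic shocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the incompressible Euler scaling, general initial data for the Boltzmann equation carry sound waves as large as the flow itself. Between reflecting walls these waves do not disperse, and they can steepen into shocks on the time scale of the flow. We justify the hydrodynamic limit through and beyond these shocks, for hard spheres in a three-dimensional channel with specular reflection, when the Reynolds number is at most a fixed small power of the inverse Mach number. The solution exists as long as the Euler flow is smooth. It is approximated in $L^2$ by the sum of that flow and of plane waves in all rational directions, whose profiles solve an infinite resonant system of Burgers equations. We prove that this system has a unique entropy solution for large data, and that only finitely many directions carry shocks on a bounded time interval. For planar data of any size, the solution of the Boltzmann equation is global in time.
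\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
We study the scaled Boltzmann equation
\begin{equation}\label{B}
\e\,\pa_tF+v\cdot\nabla_xF=\frac1{\e\ka}Q(F,F),\qquad x\in\Omega=\T^2\times(0,\pi),\quad v\in\R^3,
\end{equation}
where $\T=\R/2\pi\Z$. The Mach and Strouhal numbers are $\e$, the Knudsen number is $\e\ka$, and the Reynolds number is $1/\ka$. The particles are hard spheres:
\[
Q(F,G)=\int_{\R^3}\int_{\mathbb S^2}|(v-v_*)\cdot\om|\,\{F(v_*')G(v')-F(v_*)G(v)\}\,d\om\,dv_*,
\]
with $v'=v-[(v-v_*)\cdot\om]\om$ and $v_*'=v+v_*-v'$. The walls reflect specularly:
\begin{equation}\label{spec}
F(t,x,v)=F(t,x,\bar v)\quad\text{for }x_3\in\{0,\pi\},\qquad \bar v=(v_1,v_2,-v_3).
\end{equation}
The incompressible Euler level is the regime $\e\to0$, $\ka\to0$.

For smooth flows, the classical tool is the truncated Hilbert expansion. Caflisch \cite{Caf} used it for the compressible Euler limit, and Guo, Huang and Wang \cite{GHW} added the layers produced by a specular wall. At the incompressible level it was justified on the torus by De Masi, Esposito and Lebowitz \cite{DEL}. Our starting point is the work of Huang, Wang, Wang and Xiao \cite{HWWX}, who justified it in a channel for $\e=\delta^{n-2}$, $\ka=\delta^2$, $n\ge3$. For other boundary conditions see \cite{JK,JWWZ}. In such an expansion the leading term is divergence free and obeys the Boussinesq relation, so sound is excluded from the start.

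For data which do contain sound, Saint-Raymond \cite{SR09}, extending \cite{SR03}, proved the Euler limit of renormalized solutions. Her theorem assumes an additional bound on the solutions, and it holds while the profile of the sound waves is smooth. Bae and Kim \cite{BK} obtained rough Euler flows in the whole plane, where sound disperses. At fixed Reynolds number no shocks appear; for smooth solutions in that regime see \cite{GT}.

For flows with shocks, hydrodynamic limits were proved by Yu \cite{Yu}, by Huang, Wang, Wang and Yang \cite{HWWY}, and by Choe, Kang and Kim \cite{CKK}. These results are one-dimensional, and the shocks are present in the data. The passage from smooth data through the formation of shocks is described in \cite{CKK} as largely open.

The equations governing sound of small amplitude over long times go back to Majda and Rosales \cite{MR} and to Hunter, Majda and Rosales \cite{HMR}. For conservation laws in one dimension they were justified after the appearance of shocks by DiPerna and Majda \cite{DM} and by Schochet \cite{Sch2}. In several dimensions, the averaging method of Schochet \cite{Sch1} and Grenier \cite{Gre} led to results for smooth inviscid profiles \cite{Mas} and for fixed viscosity \cite{Dan,JL}. The Burgers structure of the acoustic resonances on the torus appears in Masmoudi \cite{Mas}. We know of no published theory for the inviscid system after shocks have formed, when it is coupled to a multidimensional flow.

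Our purpose is to prove the Euler limit of \eqref{B} for unprepared smooth data on the whole lifespan of the Euler flow, and to describe the sound waves, with their shocks, during all that time.

\subsection{Asymptotic expansion}
Let $\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $F=\mu+\e\sqrt\mu f$. Then \eqref{B} reads
\begin{equation}\label{f}
\pa_tf+\frac1\e v\cdot\nabla_xf+\frac1{\e^2\ka}\bL f=\frac1{\e\ka}\Gamma(f,f),\qquad f|_{t=0}=f_0,
\end{equation}
where
\[
\Gamma(f,g)=\mu^{-1/2}Q(\sqrt\mu f,\sqrt\mu g),\qquad \bL f=-\Gamma(\sqrt\mu,f)-\Gamma(f,\sqrt\mu).
\]
Let $\bP$ be the orthogonal projection of $L^2_v$ onto $\ker\bL$, and let $f^\perp=f-\bP f$. We identify
\[
\bP f=\{\rho+u\cdot v+\tfrac12\theta(|v|^2-3)\}\sqrt\mu\quad\text{with}\quad U=(\rho,u,\theta),\qquad |U|^2=\rho^2+|u|^2+\tfrac32\theta^2.
\]

We extend functions from $\Omega$ to $\T^3$ by the rule $f(x_1,x_2,-x_3,\bar v)=f(x,v)$, and regularity always refers to this extension. A unique solution on $\T^3$ inherits the symmetry from its data, and then satisfies \eqref{spec}. The symmetry plays no other role, so all our results also hold on $\T^3$. Throughout the paper we assume
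\begin{equation}\label{data}
\mu+\e\sqrt\mu f_0\ge0,\qquad \int_{\T^3}\bP f_0\,dx=0.
\end{equation}
The second condition is the usual normalization that $\mu$ has the mass, momentum and energy of the data. It is preserved in time.

The fast dynamics of $U$ is generated by the skew-adjoint acoustic operator
\[
\cA U=\big(\dv u,\ \nabla(\rho+\theta),\ \tfrac23\dv u\big).
\]

\subsubsection{Slow part}
A field of mean zero lies in $\ker\cA$ if and only if it has the form $V=(-\vt,u,\vt)$ with $\dv u=0$. We call such fields \emph{slow}. The orthogonal projection $\Pi$ onto them takes the solenoidal part of the velocity and sets $\vt=(3\theta-2\rho)/5$. The slow part will follow the Euler equations with heat convection:
\begin{equation}\label{E}
\pa_tu+u\cdot\nabla u+\nabla q=0,\qquad \dv u=0,\qquad \pa_t\vt+u\cdot\nabla\vt=0.
\end{equation}

\subsubsection{Acoustic part}
Let $\fc=\sqrt{5/3}$ be the speed of sound. Let $\cP$ be the set of vectors in $\Z^3$ whose components have greatest common divisor one. We call its elements \emph{rays}, and put
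\[
\om_p=p/|p|,\qquad r_p=(1,\fc\,\om_p,\tfrac23).
\]
For a family $W=(w_p)_{p\in\cP}$ of real functions of mean zero on $\T$, define
\begin{equation}\label{Et}
(\cE_\tau W)(x)=\sum_{p\in\cP}w_p\big(p\cdot x-\fc|p|\tau\big)\,r_p.
\end{equation}
The fields $e^{ijp\cdot x}r_p$, $j\ne0$, are orthogonal eigenvectors of $\cA$ with eigenvalues $i\fc j|p|$, and they span $(\ker\cA)^\perp$. Hence every $U\in L^2$ of mean zero is uniquely of the form $V+\cE_0W$. Moreover $\cE_\tau W=e^{-\tau\cA}\cE_0W$, and
\[
\|\cE_\tau W\|_{L^2}^2=\tfrac{10}3\|W\|^2,\qquad \|W\|^2:=\sum_p\|w_p\|_{L^2}^2.
\]

A \emph{link} is a quadruple $(p,j,p',j')$, with $p,p'\in\cP$ and $j,j'\in\Z\setminus\{0\}$, such that
\[
j|p|=j'|p'|\qquad\text{and}\qquad m:=jp-j'p'\ne0.
\]
Along a link, the Fourier mode $m$ of a slow field $V$ scatters one sound wave into another of the same frequency. Define
\begin{equation}\label{S}
\begin{gathered}
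\cS_p[V]W(y)=\sum_{\text{links }(p,j,p',j')}\fs\,\hat w_{p'}(j')\,e^{ijy},\\
\fs=ij|p|\,(\om_p\cdot\om_{p'})\Big(\om_p\cdot\hat u(m)+\frac\fc2\hat\vt(m)\Big).
\end{gathered}
\end{equation}
The acoustic profiles will follow the system
\begin{equation}\label{W}
\pa_tw_p+\tfrac{2\fc}3|p|\,\pa_y(w_p^2)+\cS_p[V]W=0,\qquad p\in\cP.
\end{equation}
We call $W$ an \emph{entropy solution} on $[0,T]$ if $\sup_t\sum_p|p|\,\|w_p\|_{L^2}^2<\infty$, and each $w_p\in C([0,T];L^1)$ is a bounded Kruzhkov solution of \eqref{W}, the last term being regarded as a given source.

\subsection{Main results}
We write $H^s$ for $H^s(\T^3;L^2_v)$. The space $H^s_\nu$ is defined in the same way, with the collision frequency $\nu(v)\simeq1+|v|$ as a weight in $v$. Solutions of \eqref{f} are taken in $C_tH^{11}\cap L^2_tH^{11}_\nu$.

\begin{theorem}\label{T1}
Let $V\in C([0,T];C^\infty(\T^3))$ be slow, and let $\cE_0W_0\in C^\infty(\T^3)$. Then \eqref{W} has a unique entropy solution on $[0,T]$ with $W(0)=W_0$. There are constants $C$ and $N$ such that, for $0\le t\le T$,
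\begin{equation}\label{BV}
\operatorname{TV}(w_p(t))\le C|p|^{-4}\quad\text{for all }p,\qquad \|\pa_yw_p(t)\|_{L^\infty}\le C|p|^{-4}\quad\text{for }|p|>N.
\end{equation}
\end{theorem}

The next theorem is our main result.

\begin{theorem}\label{T2}
Let $U_0=V_0+\cE_0W_0\in C^\infty(\T^3)$ have mean zero. Suppose that \eqref{E} has a smooth solution $V$ on $[0,T]$ with $V(0)=V_0$, and let $W$ be given by Theorem \ref{T1}. For every $C_0$ there are $\ka_0>0$ and $C$ with the following property. Let
\[
\ka\le\ka_0,\qquad 0<\e\le\ka^{n_0},\qquad n_0=440,
\]
and let $f_0$ satisfy \eqref{data}, $\|f_0\|_{H^{11}}\le C_0$ and $\|\bP f_0-U_0\|_{H^4}\le C_0\ka$. Then \eqref{f} has a unique solution on $[0,T]$, with $F\ge0$, and for $0\le t\le T$,
\begin{align}
\big\|f(t)-V(t)-\cE_{t/\e}W(t)\big\|_{L^2_{x,v}}&\le C\big(\ka^{1/4}+e^{-ct/(\e^2\ka)}\big),\label{main}\\
\|\Pi\bP f(t)-V(t)\|_{H^4}&\le C\ka.\label{main2}
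\end{align}
\end{theorem}

When the slow part obeys bounds for all time, so does the gas.

\begin{theorem}\label{T3}
For every $K\ge0$ there are $n$ and $\ka_0>0$ with the following property. Let $\ka\le\ka_0$ and $0<\e\le\ka^n$, and let $f_0$ satisfy \eqref{data} and $\|f_0\|_{H^{11}}\le\ka^{-K}$. Assume that either
\begin{itemize}
\item[(i)] $f_0$ does not depend on $x_2$, or
\item[(ii)] $\|\Pi\bP f_0\|_{H^2}\le\ka^2$.
\end{itemize}
Then \eqref{f} has a unique solution for all $t\ge0$. It satisfies $F\ge0$ and decays exponentially as $t\to\infty$.

In case {\rm(i)}, consider a family of such data with $\ka\to0$. Suppose that $\Pi\bP f_0\to V_0$ in $L^2$ and that the initial vorticities $\pa_1u_3-\pa_3u_1$ are bounded in $L^\infty$. Then $\Pi\bP f\to V$ in $C([0,T];L^2)$ for every $T$, where $V$ is the Yudovich solution of \eqref{E} with data $V_0$.
\end{theorem}

\begin{remark}
The time $T$ in Theorem \ref{T2} does not depend on $W_0$, and shocks do form before it. If $V_0=0$, then \eqref{W} is a family of uncoupled Burgers equations, and every nonzero $w_p$ breaks down in finite time.

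For general $V_0$, replace $W_0\neq0$ by $aW_0$ with $a$ large, and fix $p$ with $w_p(0)\neq0$. Since $\|W(t)\|\le a\|W_0\|$, estimate \eqref{S1} below gives $|\pa_y\cS_p[V]W|\le Ca$. Along a characteristic, the slope $g=\pa_yw_p$ therefore obeys $g'\le-\frac{4\fc}3|p|g^2+Ca$. Starting from $g\le-ca$, it blows up at a time $O(1/a)$.
\end{remark}

\begin{remark}
Theorem \ref{T2} has two limitations compared with \cite{HWWX}. First, it covers the scalings of that paper only for $n\ge882$. We have not optimized $n_0$. The point is that it is independent of the data and of $T$, whereas a Gr\"onwall estimate around viscous shocks costs a factor $e^{CT/\ka}$ and would only allow $1/\ka\lesssim\log(1/\e)$. Second, the reflected data are smooth, so there is no viscous boundary layer. In Theorem \ref{T3}, data with layers of width any fixed power of $\ka$ are allowed. The channel of \cite{HWWX} is included after a dilation by $\pi$.
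\end{remark}

We now explain the two main ideas.

The first is to postpone any comparison with an approximate solution. If $\|f\|_{H^2}$ is bounded by a power of $1/\ka$, then dissipation bounds the higher norms by powers of $1/\ka$ too. The small divisors of $\cA$ are polynomial. So the filtered macroscopic part of $f$ solves the viscous version of \eqref{E} and \eqref{W}, up to an error which is $\e$ times a power of $1/\ka$. That system in turn has polynomial bounds in $H^2$, because the scattering operator is skew in every Sobolev norm and the remaining acoustic nonlinearity is one-dimensional.

The second idea concerns \eqref{W}. Burgers' equation is stable in $L^1$ but not in $L^2$. The operator $\cS[V]$ has coefficients growing with $|p|$ and is controlled only by its skewness in $L^2$. We reconcile the two by an arithmetic fact: the rays joined by links with small $m$ form finite clusters (Lemma \ref{cluster}). A weight which is constant on clusters almost commutes with $\cS[V]$. Hence the high rays stay small and smooth, and we can use $L^2$ for them and $L^1$ for the finitely many others. The use of clusters is modelled on Bourgain's treatment of linear Schr\"odinger equations \cite{Bou}. Our clusters consist of directions rather than frequencies, because the nonlinearity mixes all the harmonics of a ray.

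Section \ref{s2} reduces the macroscopic equations to a forced viscous system. Section \ref{s3} proves Theorem \ref{T1} and a stability estimate. Section \ref{s4} contains the estimates for the Boltzmann equation, and Section \ref{s5} proves Theorems \ref{T2} and \ref{T3}. The resonant coefficients are computed in Appendix \ref{app}.

\medskip
\noindent{\bf Notations.} Measures on tori are normalized, and $\hat g$ denotes Fourier coefficients. In the variable $v$, the inner product and norm of $L^2_v$ are $\la\cdot,\cdot\ra$ and $|\cdot|$, and $|g|_{\nu^{\pm1}}=|\nu^{\pm1/2}g|$. We set $[V]_a=\sum_m|m|^a|\hat V(m)|$, so that $[V]_2\le C\|V\|_{H^4}$. The constants $c,C>0$ never depend on $\e$ or $\ka$. We use the following standard facts \cite{BGL,GPS}:
\begin{equation}\label{std}
\begin{gathered}
\la\bL g,g\ra\ge c|g^\perp|_\nu^2,\qquad |\Gamma(f,g)|_{\nu^{-1}}\le C(|f||g|_\nu+|f|_\nu|g|),\\
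\bP\Gamma(f,f)=0,\qquad \Gamma(\bP f,\bP f)=\tfrac12\bL\big(\mu^{-1/2}(\bP f)^2\big).
\end{gathered}
\end{equation}

\section{Reformulation of the macroscopic equations}\label{s2}

\subsection{Moment equations}
Let $A=(v\otimes v-\frac13|v|^2I)\sqrt\mu$ and $B=\frac12v(|v|^2-5)\sqrt\mu$ be the Burnett functions. Define the positive constants
\[
\lambda_1=\la A_{12},\bL^{-1}A_{12}\ra,\qquad \lambda_2=\la B_1,\bL^{-1}B_1\ra,\qquad \lambda_3=\tfrac23\lambda_1+\tfrac2{15}\lambda_2.
\]
Define the operators
\begin{align*}
\cM g&=\big(0,\ \dv\la\bL^{-1}A,g\ra,\ \tfrac23\dv\la\bL^{-1}B,g\ra\big),\\
\cQ(U,U)&=\big(0,\ \dv(u\otimes u-\tfrac13|u|^2I),\ \tfrac53\dv(\theta u)\big),\\
\cD U&=\big(0,\ \lambda_1(\Delta u+\tfrac13\nabla\dv u),\ \tfrac23\lambda_2\Delta\theta\big),
\end{align*}
where $\cQ$ is extended as a symmetric bilinear map.

\begin{lemma}\label{mom}
Let $f$ solve \eqref{f} with $\e\|f\|_{H^{11}}\le1$. Then $\tilde U=U-\e\ka\cM f^\perp$ has mean zero and satisfies
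\begin{equation}\label{Ut}
\pa_t\tilde U+\e^{-1}\cA\tilde U+\cQ(\tilde U,\tilde U)-\ka\cD\tilde U=r,
\end{equation}
where $\|r\|_{H^8}\le C(1+\|f\|_{H^{11}})\|f^\perp\|_{H^{11}_\nu}$.
\end{lemma}

\begin{proof}
The conservation laws are $\pa_tU+\e^{-1}\cA U+\e^{-1}\cM\bL f=0$. By \eqref{f},
\[
\e^{-1}\bL f=\Gamma(f,f)-\ka v\cdot\nabla_xf-\e\ka\pa_tf.
\]
The last identity in \eqref{std} gives $\cM\Gamma(\bP f,\bP f)=\cQ(U,U)$. Rotational invariance gives $\cM(v\cdot\nabla_x\bP f)=\cD U$, and clearly $\cM f=\cM f^\perp$. Hence \eqref{Ut} holds with
\begin{align*}
r={}&\ka\cM(v\cdot\nabla_xf^\perp)-\ka\cA\cM f^\perp-\cM\{\Gamma(f,f)-\Gamma(\bP f,\bP f)\}\\
&+\cQ(\tilde U,\tilde U)-\cQ(U,U)-\ka\cD(\tilde U-U).
\end{align*}
Each term contains a factor $f^\perp$ and at most three derivatives. Since $\bL^{-1}A$ and $\bL^{-1}B$ lie in $L^2_\nu$, the bound follows from \eqref{std}.
\end{proof}

\subsection{Averaging}
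For a field $Y=V+\cE_0W$ with $V=(-\vt,u,\vt)$, consider the system
\begin{equation}\label{visc}
\left\{\begin{aligned}
&\pa_tu+u\cdot\nabla u+\nabla q-\ka\lambda_1\Delta u=R^u,\qquad \dv u=0,\\
&\pa_t\vt+u\cdot\nabla\vt-\tfrac25\ka\lambda_2\Delta\vt=R^\vt,\\
&\pa_tw_p+\tfrac{2\fc}3|p|\pa_y(w_p^2)+\cS_p[V]W-\ka\lambda_3|p|^2\pa_y^2w_p=R_p.
\end{aligned}\right.
\end{equation}
Its force is the field $R=(-R^\vt,R^u,R^\vt)+\cE_0(R_p)$.

\begin{lemma}\label{avg}
Let $\tilde U\in C_tH^{10}$ be a solution of \eqref{Ut} of mean zero, with $\|\tilde U\|_{H^{10}}\le b$, where $1\le b\le1/\e$. Then there is a solution $Y\in C_tH^6$ of \eqref{visc}, of mean zero, such that
\[
\|Y-e^{t\cA/\e}\tilde U\|_{H^6}\le C\e b^2,\qquad \|R\|_{H^4}\le C(\e b^3+\|r\|_{H^8}).
\]
\end{lemma}

\begin{proof}
Put $\tau=t/\e$ and $Z=e^{\tau\cA}\tilde U$. Then
\[
\pa_tZ=-\cQ_\tau(Z,Z)+\ka\cD_\tau Z+e^{\tau\cA}r,
\]
where $\cQ_\tau$ and $\cD_\tau$ are the conjugates of $\cQ$ and $\cD$ by $e^{\tau\cA}$. In particular $\|\pa_tZ\|_{H^8}\le C(b^2+\|r\|_{H^8})$.

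Expand in eigenvectors of $\cA$. The interaction of wave vectors $k_1,k_2$ producing $k_3=k_1+k_2$ has size $O(|k_3|)$, and carries the phase $e^{i\fc\tau\sigma}$ with
\[
\sigma=\sigma_3-\sigma_1-\sigma_2,\qquad \sigma_i\in\{0,\pm|k_i|\}.
\]
We claim that $\sigma\ne0$ implies
\begin{equation}\label{div}
|\sigma|\ge(|k_1|+|k_2|+|k_3|)^{-3}.
\end{equation}
If some $\sigma_i$ vanishes, this follows from $|k_i|^2\in\Z$. If the $k_i$ are collinear, $\sigma$ is an integer multiple of some $|p|\ge1$. Otherwise $\pm\sigma$ is one of the four numbers $|k_1|\pm|k_2|\pm|k_3|$. By Heron's formula their product is $\pm4|k_1\times k_2|^2$, a nonzero integer. This proves \eqref{div}.

Let $\bar\cQ$ be the sum of the terms with $\sigma=0$. Divide each of the other terms by $i\fc\sigma$ and call the sum $\cQ^\sharp_\tau$. Then $\pa_\tau\cQ_\tau^\sharp=\cQ_\tau-\bar\cQ$. For $s\ge2$, uniformly in $\tau$,
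\[
\bar\cQ:H^{s+1}\times H^{s+1}\to H^s\qquad\text{and}\qquad \cQ^\sharp_\tau:H^{s+4}\times H^{s+4}\to H^s
\]
are bounded, the latter by \eqref{div}. Define $\bar\cD$ and $\cD^\sharp_\tau$ in the same way. They lose at most two derivatives.

Set $Y=Z+\e\cQ^\sharp_\tau(Z,Z)-\e\ka\cD^\sharp_\tau Z$. Then $\pa_tY+\bar\cQ(Y,Y)-\ka\bar\cD Y=R$, where
\[
R=e^{\tau\cA}r+2\e\cQ^\sharp_\tau(Z,\pa_tZ)-\e\ka\cD^\sharp_\tau\pa_tZ+\bar\cQ(Y,Y)-\bar\cQ(Z,Z)-\ka\bar\cD(Y-Z).
\]
Both estimates follow. Appendix \ref{app} shows that this equation is \eqref{visc}.
\end{proof}

\section{Existence and stability for the acoustic system}\label{s3}

\subsection{Links and clusters}
Consider a link. Expanding $|jp-m|^2=|jp|^2$ and $|j'p'+m|^2=|j'p'|^2$ gives
\[
2j\,p\cdot m=|m|^2=-2j'\,p'\cdot m.
\]
All the factors are integers. Therefore
\begin{equation}\label{link}
1\le|j|,\ |j'|,\ |p\cdot m|,\ |p'\cdot m|\le\tfrac12|m|^2,\qquad |m|^{-2}\le|p'|/|p|\le|m|^2.
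\end{equation}
Also, $\om_{p'}$ is the mirror image of $\om_p$ in the plane $m^\perp$. A link is thus determined by $m$ and either of its two rays. By \eqref{link},
\begin{equation}\label{sb}
|\fs|\le C|m|^2\min\{|p|,|p'|\}\,|\hat V(m)|.
\end{equation}
Summing over $m$, we obtain, for integers $a\ge0$,
\begin{align}
\|\pa_y^a\cS_p[V]W\|_{L^\infty}&\le C|p|\sum_m|m|^{2+2a}|\hat V(m)|\,\|w_{p'}\|_{L^1},\label{S1}\\
\|\cS[V]W\|&\le C[V]_2\Big(\sum_p|p|^2\|w_p\|_{L^2}^2\Big)^{1/2}.\label{S2}
\end{align}
In \eqref{S1} the sum is over those $m$ which define a link from $p$. The estimate says that scattering is smoothing on each ray.

Since $m\cdot\hat u(m)=0$, we have $\om_p\cdot\hat u(m)=\om_{p'}\cdot\hat u(m)$. So reversing a link replaces $\fs$ by $-\bar\fs$. Consequently, for every $\cP'\subset\cP$,
\begin{equation}\label{skew}
\sum_{p\in\cP'}\int_\T w_p\,\cS_p[V](\mathbf 1_{\cP'}W)\,dy=0\qquad\text{if }\sum_p|p|\,\|w_p\|_{L^2}^2<\infty.
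\end{equation}
The sum converges absolutely by \eqref{sb}. Since links preserve $j|p|$, the operator $\cS[V]$ also commutes with $D:w_p\mapsto|p|\pa_yw_p$.

We call a link \emph{short} if $|m|^{20}\le\min\{|p|,|p'|\}$. The equivalence classes of rays generated by short links are called \emph{clusters}.

\begin{lemma}\label{cluster}
If $p$ and $\tilde p$ lie in the same cluster, then $|\tilde p|\le\max\{|p|,16\}^2$.
\end{lemma}

\begin{proof}
Let $H=\max\{|p|,16\}$ and $M=H^{1/10}$, and suppose that the claim fails. Take a shortest chain of short links $p_0,\dots,p_n$ with $|p_0|\le H$ and $|p_n|>H^2$. By minimality the rays are distinct, and $H<|p_i|\le H^2$ for $0<i<n$.

Let $m_i$ be the vector of the link between $p_{i-1}$ and $p_i$. Then $|m_i|\le M$. By \eqref{link}, consecutive lengths differ by a factor at most $M^2$, so $n\ge2$. The vectors $m_i$ and $m_{i+1}$ are not parallel, since otherwise the two reflections would cancel and $p_{i+1}=p_{i-1}$.

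For $0<i<n$ put $e_i=m_i\times m_{i+1}$. This is an integer vector with $1\le|e_i|\le M^2$, and
\[
p_i\times e_i=(p_i\cdot m_{i+1})m_i-(p_i\cdot m_i)m_{i+1}.
\]
By \eqref{link}, the right side is a nonzero integer vector of length at most $M^3$. Hence the sine $\alpha_i$ of the angle between $p_i$ and $e_i$ satisfies
\begin{equation}\label{alpha}
M^{-2}\le\alpha_i|p_i|\le M^3.
\end{equation}

Let $0<i<n-1$. The reflection in $m_{i+1}^\perp$ fixes $e_i$ and $e_{i+1}$, and exchanges $\om_{p_i}$ and $\om_{p_{i+1}}$. So the sine of the angle between $p_i$ and $e_{i+1}$ is $\alpha_{i+1}$. The sine of the angle between $e_i$ and $e_{i+1}$ is therefore at most
\[
\alpha_i+\alpha_{i+1}\le2M^3/H<M^{-4}.
\]
Two non-parallel integer vectors of length at most $M^2$ make an angle with sine at least $M^{-4}$. Hence $e_i$ and $e_{i+1}$ are parallel, and $\alpha_{i+1}=\alpha_i$.

Now \eqref{alpha} gives $|p_{n-1}|\le M^5|p_1|$. Thus $|p_n|\le M^9H<H^2$, a contradiction.
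\end{proof}

\subsection{Existence}
We prove the existence part of Theorem \ref{T1} in four steps.

\smallskip
{\it Step 1. Approximation.} Given an integer $J\geq1$, keep only the rays with $|p|\le J$ and the links between them, and add the viscosity $J^{-1}\pa_y^2w_p$ to the right side of \eqref{W}. This is a finite parabolic system. By \eqref{skew}, $\|W(t)\|\le\|W_0\|$. By \eqref{S1}, each $w_p$ then solves a viscous Burgers equation with a source bounded in every $C^a(\T)$. So there is a smooth solution on $[0,T]$. The estimates below are uniform in $J$.

\smallskip
{\it Step 2. Decay in $p$.} Let $h(p)$ be the least length of a ray in the cluster of $p$. By Lemma \ref{cluster},
\[
\tfrac1{16}|p|^{1/2}\le h(p)\le|p|.
\]
Multiply the equation for $w_p$ by $h(p)^{20}w_p$, integrate, and sum over $p$. Pairing each link with its reverse, we find
\[
\frac d{dt}\sum_ph(p)^{20}\|w_p\|_{L^2}^2\le\sum_{\rm links}\big|h(p)^{20}-h(p')^{20}\big|\,|\fs|\,|\hat w_p(j)|\,|\hat w_{p'}(j')|.
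\]
Short links contribute nothing. For every other link, \eqref{link} gives $\max\{|p|,|p'|\}\le|m|^{22}$. For fixed $m$ the map $p\mapsto p'$ is injective. By \eqref{sb} and the Cauchy--Schwarz inequality, the right side is at most $C[V]_{464}\|W_0\|^2$. The initial value of the weighted sum is finite. Hence
\begin{equation}\label{dec}
\|w_p(t)\|_{L^2}\le C|p|^{-5}.
\end{equation}

\smallskip
{\it Step 3. Estimates on each ray.} Insert \eqref{dec} in \eqref{S1} and use $|p'|\ge|p|/|m|^2$. This gives
\begin{equation}\label{src}
\|\cS_p[V]W\|_{W^{1,\infty}}\le C[V]_{14}\,|p|^{-4}.
\end{equation}
The total variation estimate for the viscous Burgers equation now yields $\|\pa_yw_p(t)\|_{L^1}\le C|p|^{-4}$.

Let $g(t)=\|\pa_yw_p(t)\|_{L^\infty}$. The maximum principle gives
\[
g(t)\le C_1|p|^{-4}+\tfrac{4\fc}3|p|\int_0^tg(t')^2\,dt',
\]
with $C_1$ independent of $p$. If $|p|^3>6\fc\,TC_1$, a continuity argument shows that $g\le2C_1|p|^{-4}$ on $[0,T]$. Thus \eqref{BV} holds.

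\smallskip
{\it Step 4. The limit.} For each $p$, the functions $w_p$ are bounded in $BV$, and $\pa_tw_p$ is bounded in $H^{-2}$. Along a subsequence $J\to\infty$, every $w_p$ therefore converges in $C([0,T];L^2)$. By \eqref{S1} and dominated convergence, the sources converge uniformly. The limit satisfies Kruzhkov's entropy inequalities and the bounds \eqref{BV}, \eqref{dec} and \eqref{src}. It is the required solution. \qed

\subsection{Stability}
The next proposition gives the uniqueness in Theorem \ref{T1}, and it also controls the viscous solutions.

\begin{proposition}\label{stab}
Let $V$ and $W$ be as in the preceding subsection. Let $\tilde V$ be slow, with $\sup_t[\tilde V]_2\le C_2$. Assume that one of the following holds on $[0,T]$:
\begin{itemize}
\item[(a)] $0<\ka\le1$, $\cE_0\tilde W\in C_tH^6$, and $\tilde W$ solves the last equation of \eqref{visc} with slow field $\tilde V$ and a force $R\in L^1_tH^4$;
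\item[(b)] $\ka=0$, $R=0$, and $\tilde W$ is an entropy solution of \eqref{W} with slow field $\tilde V$.
\end{itemize}
Then $d_p=\tilde w_p-w_p$ satisfies
\[
\sum_{|p|\le N}\|d_p(t)\|_{L^1}+\Big(\sum_{|p|>N}\|d_p(t)\|_{L^2}^2\Big)^{1/2}\le C\zeta,
\]
where $C$ depends only on $V$, $W_0$, $T$ and $C_2$, and
\[
\zeta=\sqrt\ka+\|\tilde W(0)-W_0\|+\sup_t[\tilde V-V]_2+\int_0^T\|R\|_{L^2}\,dt.
\]
\end{proposition}

\begin{proof}
Denote the two terms on the left by $X_1(t)$ and $X_2(t)$. The difference of the source terms on the ray $p$ is
\[
G_p=-\cS_p[\tilde V]d+G_p',\qquad G'_p=R_p-\cS_p[\tilde V-V]W.
\]
By \eqref{S2} and \eqref{dec}, $\int_0^T\|G'\|\,dt\le C\zeta$.

\smallskip
{\it Step 1. Low rays.} Let $|p|\le N$. We use the doubling of variables of Kruzhkov and Kuznetsov \cite{Kru,Kuz}. Take an even mollifier $\varphi_\ell$ of width $\ell$, and let
\[
I(t)=\iint|\tilde w_p(t,y)-w_p(t,y')|\,\varphi_\ell(y-y')\,dy\,dy'.
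\]
The entropy inequalities give
\[
I(t)\le I(0)+\int_0^t\big(\|G_p\|_{L^1}+C\ell+C\ka/\ell\big)\,dt'.
\]
The term $C\ell$ comes from the Lipschitz bound \eqref{src} on the source of $w_p$. The term $C\ka/\ell$ comes from the viscosity, after one integration by parts in $y'$ and use of the bound on $\operatorname{TV}(w_p)$. That bound also gives $|I-\|d_p\|_{L^1}|\le C\ell$.

Take $\ell=\sqrt\ka$ in case (a), and let $\ell\to0$ in case (b). By \eqref{S1}, $\|\cS_p[\tilde V]d\|_{L^1}\le C(X_1+X_2)$. Hence
\begin{equation}\label{X1}
X_1(t)\le C\zeta+C\int_0^t(X_1+X_2)\,dt'.
\end{equation}

\smallskip
{\it Step 2. High rays.} For $|p|>N$ the function $w_p$ is Lipschitz. So we may use the relative entropy inequality \cite[Chapter V]{Daf}, which in case (a) is the usual energy estimate:
\[
\frac12\frac d{dt}\|d_p\|_{L^2}^2\le\frac{2\fc}3|p|\,\|\pa_yw_p\|_{L^\infty}\|d_p\|_{L^2}^2+\frac{\ka\lambda_3}4|p|^2\|\pa_yw_p\|_{L^2}^2+\int_\T G_pd_p\,dy.
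\]
Sum over $|p|>N$. By \eqref{BV}, the first two terms give at most $CX_2^2+C\ka$.

In the contribution of $\cS[\tilde V]d$, the links between two high rays cancel by \eqref{skew}. For a link with $|p'|\le N$, we have $|\fs|\le CN|m|^2|\hat{\tilde V}(m)|$ by \eqref{sb}, and $|\hat d_{p'}(j')|\le\|d_{p'}\|_{L^1}$. These links give at most $CX_1X_2$. Therefore
\begin{equation}\label{X2}
X_2(t)^2\le C\zeta^2+C\int_0^t\big(X_1+X_2+\|G'\|\big)X_2\,dt'.
\end{equation}

Let $X(t)=\sup_{t'\le t}(X_1+X_2)$. Then \eqref{X1} and \eqref{X2} imply $X(t)^2\le C\zeta^2+C\int_0^tX^2\,dt'$. Gr\"onwall's inequality concludes the proof.
\end{proof}

Case (b) with $\tilde V=V$ and $\tilde W(0)=W_0$ completes the proof of Theorem \ref{T1}.

\section{Uniform estimates for the Boltzmann equation}\label{s4}

\subsection{Energy estimate}
For $k\in\Z^3\setminus\{0\}$, let
\[
\gamma_k=\frac{\ka|k|^2}{1+\e^2\ka^2|k|^2},
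\]
and put $\gamma_0=\ka$. Then $\gamma_k\ge\ka/2$ for all $k$.

\begin{lemma}\label{en}
There are $c_0>0$ and quadratic functionals $E_s\simeq\|f\|_{H^s}^2$, $s\in\{2,11\}$, with the following property. Every solution of \eqref{f} and \eqref{data} with $\e\|f\|_{H^{11}}\le c_0$ satisfies
\begin{equation}\label{En}
\frac{dE_s}{dt}+c\sum_k\gamma_k(1+|k|^2)^s|\hat f(k)|^2+\frac c{\e^2\ka}\|f^\perp\|_{H^s_\nu}^2\le\frac C\ka\|f\|_{H^2}^2\|f\|_{H^s}^2.
\end{equation}
\end{lemma}

\begin{proof}
We use Kawashima's compensating function \cite{Kaw}. This is a bounded family of operators
\[
\mathsf K(\om)g=\sum_{a,b}\mathsf k_{ab}(\om)\la g,\psi_b\ra\psi_a,\qquad \om\in\mathbb S^2,
\]
where the $\psi_a$ are finitely many polynomials times $\sqrt\mu$. The operator $i\mathsf K(\om)$ is self-adjoint, and
\[
\operatorname{Re}\la\mathsf K(\om)(v\cdot\om)g,g\ra+\la\bL g,g\ra\ge c|g|^2.
\]
Fix $k\ne0$, and let $\xi=\e\ka k$, $t'=t/(\e^2\ka)$ and $g=\hat f(k)$. Then
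\[
\pa_{t'}g+iv\cdot\xi\,g+\bL g=\e\hat\Gamma(k),\qquad \Gamma=\Gamma(f,f),\qquad \bP\Gamma=0.
\]
For a small fixed $\beta>0$, the form
\[
E^k=|g|^2-\frac{\beta|\xi|}{1+|\xi|^2}\la i\mathsf K(\xi/|\xi|)g,g\ra
\]
is comparable to $|g|^2$. Differentiating it and using Young's inequality, we get
\[
\frac{dE^k}{dt'}+\frac{c|\xi|^2}{1+|\xi|^2}|g|^2+c|g^\perp|_\nu^2\le C\e^2|\hat\Gamma(k)|_{\nu^{-1}}^2.
\]
For $k=0$ we take $E^0=|g|^2$ and recall that $\bP g=0$.

Multiply by $(1+|k|^2)^s$, sum over $k$, and return to the variable $t$. We obtain \eqref{En} with right side $C\ka^{-1}\|\Gamma\|^2_{H^s_{\nu^{-1}}}$. By \eqref{std} and Young's convolution inequality,
\begin{equation}\label{Gam}
\|\Gamma\|_{H^s_{\nu^{-1}}}\le C\|f\|_{H^2}\|f\|_{H^s}+C\|f\|_{H^s}\|f^\perp\|_{H^s_\nu}.
\end{equation}
The last term is absorbed if $c_0$ is small.
\end{proof}

We recall the local theory; see \cite{Guo}. On the interval $[0,\e^2\ka]$, consider the norm
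\[
\|f\|_*=\sup_t\|f\|_{H^{11}}+(\e^2\ka)^{-1/2}\|f\|_{L^2_tH^{11}_\nu}.
\]
By \eqref{std} and the basic energy estimate, the bilinear Duhamel term in \eqref{f} is bounded by $C\e\|f\|_*\|g\|_*$. After decreasing $c_0$, data with $\e\|f_0\|_{H^{11}}\le c_0$ therefore give a unique solution on that interval. The usual iteration with explicit gain term shows that $F\ge0$. A solution can thus be continued as long as $\e\|f\|_{H^{11}}\le c_0$.

\subsection{Reduction to the viscous system}
The constants in the next proposition are absolute.

\begin{proposition}\label{red}
Let $\ka$ be small, $\Lambda\ge1$, $\Theta=(\Lambda/\ka)^{11}$ and $\e\le\Theta^{-5}$. Let $f$ solve \eqref{f} and \eqref{data} on $[0,t_1]$, where $t_1\le\ka^{-2}$. Suppose that $\|f_0\|_{H^{11}}\le\Lambda$ and that, on this interval,
\begin{equation}\label{boot}
\|f\|_{H^2}\le\Lambda,\qquad \e\|f\|_{H^{11}}\le c_0.
\end{equation}
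Then
\begin{equation}\label{hi}
\|f(t)\|_{H^{11}}\le C\Theta,\qquad \|f^\perp(t)\|_{H^2}\le e^{-ct/(\e^2\ka)}\|f_0\|_{H^2}+C\Theta^{-1}.
\end{equation}
Moreover, \eqref{visc} has a solution $Y\in C([0,t_1];H^6)$ of mean zero, with a force $R$, such that
\begin{equation}\label{err}
\sup_t\|Y-e^{t\cA/\e}U\|_{H^6}+\int_0^{t_1}\|R\|_{H^4}\,dt\le C\Theta^{-1}.
\end{equation}
\end{proposition}

\begin{proof}
{\it Step 1. The high norm.} Let $k_*=C_3\Lambda/\ka$ with $C_3$ large. Since $\e\ka k_*\le1$, we have $\gamma_k\ge C_3^2\Lambda^2/(2\ka)$ for $|k|\ge k_*$. So in \eqref{En} with $s=11$, these frequencies are absorbed by the left side. The others contribute at most $C\ka^{-1}\Lambda^2k_*^{18}\Lambda^2$. Therefore
\[
\frac{dE_{11}}{dt}+c\ka E_{11}+\frac c{\e^2\ka}\|f^\perp\|_{H^{11}_\nu}^2\le C\ka^{-1}\Lambda^4(\Lambda/\ka)^{18}.
\]
This gives the first bound in \eqref{hi}. Since $t_1\le\ka^{-2}$, it also gives
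\begin{equation}\label{mic}
\int_0^{t_1}\|f^\perp\|_{H^{11}_\nu}^2\,dt\le C\e^2\Theta^2.
\end{equation}

{\it Step 2. The microscopic part.} Take the $H^2$ inner product of \eqref{f} with $f^\perp$. The transport of $f^\perp$ drops out. By \eqref{Gam},
\[
\frac12\frac d{dt}\|f^\perp\|_{H^2}^2+\frac c{\e^2\ka}\|f^\perp\|_{H^2_\nu}^2\le\frac{C\Theta}\e\|f^\perp\|_{H^2}+\frac{C\Lambda}{\e\ka}\big(\Lambda+\|f^\perp\|_{H^2_\nu}\big)\|f^\perp\|_{H^2_\nu}.
\]
Since $\e\Lambda$ is small, it follows that
\[
\|f^\perp(t)\|_{H^2}\le e^{-ct/(\e^2\ka)}\|f_0\|_{H^2}+C\e(\ka\Theta+\Lambda^2).
\]
This proves the second bound in \eqref{hi}.

{\it Step 3. The macroscopic part.} By Lemma \ref{mom} and \eqref{mic},
\[
\|\tilde U-U\|_{H^{10}}\le C\e\Theta,\qquad \int_0^{t_1}\|r\|_{H^8}\,dt\le C\ka^{-1}\e\Theta^2.
\]
Apply Lemma \ref{avg} with $b=C\Theta$. The left side of \eqref{err} is at most $C\ka^{-2}\e\Theta^3\le C\Theta^{-1}$.
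\end{proof}

\subsection{Polynomial bound for the sound waves}
The following bound does not depend on the slow part.

\begin{lemma}\label{ac}
Let $Y=V+\cE_0W\in C([0,t_1];H^6)$ solve \eqref{visc}, with $\int_0^{t_1}\|R\|_{H^4}\,dt\le1$. Then
\[
\|W(t)\|\le\|W(0)\|+1,\qquad \|\cE_0W(t)\|_{H^2}\le C\|\cE_0W(0)\|_{H^2}+C\ka^{-6}(1+\|W(0)\|)^7.
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{skew}. For the second, apply $D^2$ to the equation for $w_p$, multiply by $D^2w_p$, integrate and sum. Since $D$ commutes with $\cS[V]$, the scattering term drops out again.

On each ray, the nonlinear term is a constant multiple of $\int Dw\,(D^2w)^2\,dy$. Because $|p|\ge1$, we have $\|Dw\|_{L^\infty}^2\le C\|Dw\|_{L^2}\|D^2w\|_{L^2}$ uniformly in $p$. By interpolation, the nonlinear term is bounded by
\[
C\|w\|_{L^2}^{7/6}\|D^3w\|_{L^2}^{11/6}\le\tfrac12\ka\lambda_3\|D^3w\|_{L^2}^2+C\ka^{-11}\|w\|_{L^2}^{14}.
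\]
Now $\sum_p\|w_p\|_{L^2}^{14}\le\|W\|^{14}$ and $\|D^3w\|_{L^2}\ge\|D^2w\|_{L^2}$. So $X=\|D^2W\|$ satisfies
\[
\frac d{dt}X^2+c\ka X^2\le C\ka^{-11}\|W\|^{14}+CX\|R\|_{H^2}.
\]
Since $X\simeq\|\cE_0W\|_{H^2}$, the result follows.
\end{proof}

\section{Proofs of Theorems \ref{T2} and \ref{T3}}\label{s5}

\subsection{Proof of Theorem \ref{T2}}
Take $\Lambda=\ka^{-7}$. Then $\Theta=\ka^{-88}$, and the hypothesis $\e\le\ka^{440}$ is $\e\le\Theta^{-5}$. Let $\ka$ be so small that $T\le\ka^{-2}$ and $C_0\le\Lambda/2$.

Let $t_1\le T$ be the largest time up to which the solution exists and satisfies \eqref{boot}. Proposition \ref{red} gives a solution $Y=\tilde V+\cE_0\tilde W$ of \eqref{visc} on $[0,t_1]$, with $\|Y(0)-U_0\|_{H^4}\le C\ka$.

\smallskip
{\it Step 1. The slow part.} The first two equations of \eqref{visc} do not involve $\tilde W$. Subtract \eqref{E} from them and treat $\ka\Delta V$ as a force. The standard $H^4$ energy estimate gives
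\[
\frac d{dt}\|\tilde V-V\|_{H^4}\le C(1+\|\tilde V-V\|_{H^4})\|\tilde V-V\|_{H^4}+C\ka+C\|R\|_{H^4}.
\]
By \eqref{err} and Gr\"onwall's inequality, for small $\ka$,
\begin{equation}\label{VV}
\sup_{t\le t_1}\|\tilde V-V\|_{H^4}\le C\ka.
\end{equation}

{\it Step 2. Continuation.} Lemma \ref{ac} gives $\|\cE_0\tilde W\|_{H^2}\le C\ka^{-6}$. Together with \eqref{hi}, \eqref{err} and \eqref{VV}, this shows that on $[0,t_1]$,
\[
\|f\|_{H^2}\le C\ka^{-6}\le\Lambda/2,\qquad \e\|f\|_{H^{11}}\le C\Theta^{-4}\le c_0/2.
\]
Both bounds in \eqref{boot} are improved, so $t_1=T$. Since $\Pi e^{\tau\cA}=\Pi$, estimate \eqref{main2} follows from \eqref{err} and \eqref{VV}.

\smallskip
{\it Step 3. The acoustic part.} By \eqref{err} and \eqref{VV}, Proposition \ref{stab} applies with $\zeta\le C\sqrt\ka$.

For $|p|\le N$, the source $\cS_p[\tilde V]\tilde W$ is bounded in $L^\infty$ by \eqref{S1} and Lemma \ref{ac}. The force $R_p$ is bounded in $L^1_tL^\infty$. So $\|\tilde w_p\|_{L^\infty}\le C$ by the maximum principle, and
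\[
\|d_p\|_{L^2}^2\le C\|d_p\|_{L^1}\le C\sqrt\ka.
\]
The high rays are already controlled in $L^2$. Hence $\|\tilde W-W\|\le C\ka^{1/4}$.

Finally, by \eqref{err}, $U$ differs from $e^{-t\cA/\e}Y=\tilde V+\cE_{t/\e}\tilde W$ by at most $C\Theta^{-1}$. Combining this with \eqref{hi} and \eqref{VV} gives \eqref{main}. \qed

\subsection{Proof of Theorem \ref{T3}}
Let $\Lambda=\ka^{-K_1}$, where $K_1>K$ is fixed below, and let $n=55(K_1+1)$. Let $t_1\le\ka^{-2}$ be the largest time up to which the solution exists and satisfies \eqref{boot}. Let $Y=\tilde V+\cE_0\tilde W$ be given by Proposition \ref{red}, and write $\tilde V=(-\vt,u,\vt)$. Note that $\|Y(0)\|_{H^6}\le C\ka^{-K}$.

\smallskip
{\it Step 1. Bounds up to time $\ka^{-2}$.} We claim that $\|\tilde V\|_{H^2}\le C\ka^{-K'}$, with $K'$ depending only on $K$.

In case (ii), the energy estimate is
\[
\frac12\frac d{dt}\|\tilde V\|_{H^2}^2+c\ka\|\tilde V\|_{H^3}^2\le C\|\tilde V\|_{H^2}\|\tilde V\|_{H^3}^2+C\|R\|_{H^2}\|\tilde V\|_{H^2}.
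\]
By continuity, $\|\tilde V\|_{H^2}\le C\ka^2$.

In case (i), $Y$ is independent of $x_2$. The field $u'=(u_1,u_3)$ solves the two-dimensional Navier--Stokes equations with a force, while $u_2$ and $\vt$ are passive scalars. The vorticity $\varpi=\pa_1u_3-\pa_3u_1$ satisfies $\|\varpi\|_{L^2}\le C\ka^{-K}$. By Ladyzhenskaya's inequality,
\[
\int|\nabla u'||\nabla\varpi|^2\,dx\le C\|\varpi\|_{L^2}^{3/2}\|\Delta\varpi\|_{L^2}^{3/2}.
\]
Therefore
\[
\frac d{dt}\|\nabla\varpi\|_{L^2}^2+c\ka\|\nabla\varpi\|_{L^2}^2\le C\ka^{-3}\|\varpi\|_{L^2}^6+C\|R\|_{H^2}\|\nabla\varpi\|_{L^2}.
\]
This bounds $\|u'\|_{H^2}$ by a power of $1/\ka$. For $\phi=u_2$ or $\phi=\vt$, we have $\|\phi\|_{L^2}\le C\ka^{-K}$ and
\[
\frac d{dt}\|\phi\|_{H^2}^2+c\ka\|\phi\|_{H^3}^2\le C\ka^{-1}\|u'\|_{H^2}^2\|\phi\|_{H^2}^2+C\|R\|_{H^2}\|\phi\|_{H^2}.
\]
The inequality $\|\phi\|_{H^2}\le\|\phi\|_{L^2}^{1/3}\|\phi\|_{H^3}^{2/3}$ and Young's inequality complete the proof of the claim.

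By Lemma \ref{ac}, \eqref{hi} and \eqref{err}, we conclude that $\|f\|_{H^2}\le C\ka^{-K''}$, with $K''\geq K$ depending only on $K$. Choose $K_1=K''+1$. For small $\ka$ the bounds \eqref{boot} are improved, so $t_1=\ka^{-2}$.

\smallskip
{\it Step 2. Large times.} The nonlinear terms in \eqref{visc} conserve the $L^2$ norm, and $Y$ has mean zero. Hence
\[
\|Y(t_1)\|_{L^2}\le Ce^{-c/\ka}\Lambda+C\Theta^{-1}\le C\Theta^{-1}.
\]
By \eqref{hi} and \eqref{err}, $\|f(t_1)\|_{L^2}\le C\Theta^{-1}$. Interpolation with the bound in $H^{11}$ gives
\[
\|f(t_1)\|_{H^2}\le C\Theta^{-7/11}\le C\ka^7.
\]
As long as $\|f\|_{H^2}\le\ka^2$ and $\e\|f\|_{H^{11}}\le c_0$, the right side of \eqref{En} is absorbed, and
\[
\frac{dE_s}{dt}+c\ka E_s\le0,\qquad s=2,\ 11.
\]
So these two conditions persist for all $t\ge t_1$. The solution is global and decays exponentially.

\smallskip
{\it Step 3. The Yudovich limit.} Fix $T$. By \eqref{err} it suffices to consider $\tilde V$. The maximum principle and \eqref{err} bound $\varpi$ in $L^\infty$. Hence $u'$ is compact in $C([0,T];L^2)$. Each limit is a solution of the two-dimensional Euler equations with bounded vorticity, and is therefore unique \cite{Yud}.

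The scalars $\phi=u_2,\vt$ are bounded in $L^2$, and they converge weakly, uniformly in time, to a solution $\phi_\infty$ of the transport equation. By \cite{DL} this solution is unique, belongs to $C([0,T];L^2)$, and conserves the $L^2$ norm. On the other hand, $\|\phi(t)\|_{L^2}\le\|\phi_\infty(0)\|_{L^2}+o(1)$. So the convergence is strong, uniformly on $[0,T]$. \qed

\appendix
\section{Calculation of the resonant terms}\label{app}
We identify the operators $\bar\cQ$ and $\bar\cD$ of Lemma \ref{avg}. For a barotropic gas the corresponding calculation is in \cite{Mas,Dan}.

Write an acoustic mode as $e^{i\sigma\om\cdot x}r(\om)$, where $r(\om)=(1,\fc\om,\frac23)$, $\om=\om_p$ and $\sigma=j|p|$. Slow modes have $\sigma=0$. Recall that $|r(\om)|^2=\frac{10}3$, and that temperature components carry the weight $\frac32$. An interaction is resonant when $\sigma_3=\sigma_1+\sigma_2$. In particular, no resonant interaction involves exactly one acoustic mode.

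\smallskip
{\it Case 1. Three slow modes.} For $V=(-\vt,u,\vt)$, the velocity in $\Pi\cQ(V,V)$ is the solenoidal part of $\dv(u\otimes u)$. Its temperature is $\frac35\cdot\frac53\dv(\vt u)=u\cdot\nabla\vt$.

\smallskip
{\it Case 2. Two acoustic modes with slow output.} Here $\sigma_2=-\sigma_1$ and $k_3=\sigma_1(\om_1-\om_2)$. The temperature component is proportional to $k_3\cdot(\om_1+\om_2)=0$. Up to a gradient, the velocity component is proportional to
\[
(k_3\cdot\om_1)\om_2+(k_3\cdot\om_2)\om_1=-(1-\om_1\cdot\om_2)\,k_3,
\]
which is again a gradient. So this case contributes nothing.

\smallskip
{\it Case 3. A slow and an acoustic mode with acoustic output.} The inputs are $\hat V(m)e^{im\cdot x}$ and $e^{i\sigma\om'\cdot x}r(\om')$. The output has wave vector $\sigma\om=\sigma\om'+m$, with the same $\sigma$. This is exactly a link. The inner product of $2\cQ$ with $r(\om)$ is
\[
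i\sigma\fc^2\Big\{2(\om\cdot\hat u)(\om\cdot\om')-\tfrac23\,\om'\cdot\hat u\Big\}+\tfrac53\,i\sigma\Big\{\fc\,\hat\vt\,\om\cdot\om'+\tfrac23\,\om\cdot\hat u\Big\}.
\]
Use $\fc^2=\frac53$ and $\om\cdot\hat u=\om'\cdot\hat u$, and divide by $\frac{10}3$. The result is the coefficient $\fs$ in \eqref{S}.

\smallskip
{\it Case 4. Three acoustic modes.} Squaring the identity $(\sigma_1+\sigma_2)\om_3=\sigma_1\om_1+\sigma_2\om_2$ gives $\om_1=\om_2=\om_3$. So the three modes lie on one ray, and all interactions within a ray are resonant. For $U=w(p\cdot x)r_p$,
\[
\cQ(U,U)=|p|\,\pa_y(w^2)\,\big(0,\ \tfrac{10}9\om_p,\ \tfrac{10}9\fc\big).
\]
The component of this field along $r_p$ is $\frac3{10}\cdot\frac{20}9\fc\,|p|\pa_y(w^2)=\frac{2\fc}3|p|\pa_y(w^2)$.

\smallskip
Finally, $\bar\cD$ is the part of $\cD$ which preserves each eigenspace of $\cA$. On slow fields it acts as $\lambda_1\Delta$ on $u$ and as $\frac35\cdot\frac23\lambda_2\Delta$ on $\vt$. On the ray $p$ it acts as
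\[
\tfrac3{10}\big(\tfrac{20}9\lambda_1+\tfrac49\lambda_2\big)|p|^2\pa_y^2=\lambda_3|p|^2\pa_y^2.
\]
This gives \eqref{visc}. \qed

\end{document}
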